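# Diophantine exponents of arbitrary nilpotent Lie groups and the rationality conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** Aka, Breuillard, Rosenzweig and de Saxcé characterised the nilpotent Lie groups in which $k$ random elements have a finite Diophantine exponent $\beta_k$. They later computed $\beta_k$ for rational groups, and conjectured that $\lim_k\beta_k$ exists and is rational for every Diophantine nilpotent Lie group. We treat all connected nilpotent Lie groups, with arbitrary real structure constants. For every $k$ we determine, at all large scales and up to logarithmic factors, how closely words in $k$ random elements approach the identity. We then prove the conjecture in a stronger form: for large $k$, the exponent $\beta_k$ is a rational function of $k$ with rational coefficients. Examples show that the threshold on $k$ cannot be bounded in terms of the dimension, and that the limit is not determined by the algebraic relations among the structure constants.

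## 1. Introduction

### 1.1. Known results

Let $G$ be a connected nilpotent real Lie group of dimension $d\ge1$ and class $s$, with Lie algebra $\mathfrak g$. Fix a left-invariant geodesic metric inducing its topology, for instance a Riemannian one. For $\mathbf g\in G^k$ and real $n\ge1$, let $B_{\mathbf g}(n)$ be the word ball of radius $n$ in the group generated by $\mathbf g$. Put
$$\delta_{\mathbf g}(n)=\min_{1\ne\gamma\in B_{\mathbf g}(n)}\operatorname{dist}(1,\gamma),\qquad \beta(\mathbf g)=\limsup_{n\to\infty}\frac{-\log\delta_{\mathbf g}(n)}{\log|B_{\mathbf g}(n)|}.$$
The group $G$ is *Diophantine for $k$-tuples* if $\beta(\mathbf g)$ is essentially bounded on $G^k$ for Haar measure. It is *Diophantine* if this holds for every $k$.

The main theorem of Aka, Breuillard, Rosenzweig and de Saxcé [1, Theorem 1.1] states that $G$ is Diophantine for $k$-tuples if and only if the ideal of laws of $\mathfrak g$ on $k$ letters is a Diophantine subspace of the free nilpotent Lie algebra. This means that, for some $A$, every integer vector $v$ outside the ideal is at distance $\gg\|v\|^{-A}$ from it. They also bounded $\liminf\beta_k$ and $\limsup\beta_k$, and asked whether the limit exists [1, §5.2].

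In [2] the same authors proved that, for simply connected $G$, the exponent $\beta(\mathbf g)$ is almost surely a constant $\beta_k$. When $\mathfrak g$ and the metric are defined over $\mathbb Q$, they computed $\beta_k$ in terms of exact algebraic obstructions, called pencils. In that case they showed that $\beta_k$ is a rational function of $k$ beyond a threshold depending only on $d$. Breuillard and de Saxcé [4] extended the pencil formula to algebraic coefficients and proved a Roth-type theorem.

For transcendental coefficients, pencils in general give only upper and lower bounds. The following is posed in [2, §1]; to my knowledge it has remained open.

> **Rationality conjecture.** If $G$ is a Diophantine connected nilpotent Lie group with a left-invariant geodesic metric, then $\lim_{k\to\infty}\beta_k$ exists and is rational.

### 1.2. Notation

There is a discrete subgroup $Z$ of the centre of $\mathfrak g$ such that $\exp Y=\exp Y'$ if and only if $Y-Y'\in Z$.

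By Berestovskii's theorem [3], the metric is a Carnot–Carathéodory–Finsler metric. By the ball-box theorem [10], there are a basis $\mathbf Y=(Y_1,\dots,Y_d)$ of $\mathfrak g$, with dual basis $(\xi_j)$, and integers $1\le w_j\le s$ such that
$$\operatorname{dist}(1,\exp Y)\asymp|Y|':=\max_j|\xi_j(Y)|^{1/w_j}\quad\text{for }Y\text{ near }0.\tag{1}$$
For a Riemannian metric all $w_j$ equal $1$. Write $w(J)=\sum_{j\in J}w_j$ for $J\subset\{1,\dots,d\}$.

Let $\mathcal F_k$ be the free $s$-step nilpotent real Lie algebra on $x_1,\dots,x_k$. A *law* is an element of $\mathcal F_k$ that vanishes identically on $\mathfrak g^k$. The quotient of $\mathcal F_k$ by the real span of the *rational* laws is a graded Lie algebra $\bigoplus_{i=1}^sV_k^{[i]}$. Put
$$V_k^{[0]}=\operatorname{span}_{\mathbb R}Z,\qquad V_k=\bigoplus_{i=0}^sV_k^{[i]},\qquad \tau_k=\sum_{i=1}^s i\dim V_k^{[i]}.$$
Give degree $i\ge1$ the weight $a_i=i$, and degree $0$ the weight $a_0=s$. For $v\in V_k$ and $X\in\mathfrak g^k$, define $v(X)\in\mathfrak g$ by substitution, treating elements of degree $0$ as constants.

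Let $\Delta^+$ be the image of $\mathcal F_k(\mathbb Z)$ and let $\Delta=Z\oplus\Delta^+$. This is a lattice in $V_k$. Declare a homogeneous $\mathbb Z$-basis of $\Delta$ to be orthonormal. The height $H(W)\ge1$ of a rational subspace $W$ is the covolume of $W\cap\Delta$ in $W$, with $H(0)=1$.

The group $GL_k(\mathbb R)$ acts on $V_k$ by linear substitution, trivially in degree $0$. Let $\mathcal W_k$ be the set of invariant rational subspaces. Each $W\in\mathcal W_k$ is graded, because scalar matrices separate the degrees. Put $\operatorname{wt}W=\sum_i a_i\dim W^{[i]}$.

Choose a homogeneous orthonormal basis $(u_i)$ of $W$. For a set $I$ of indices, let $a(I)$ be the total weight of the $u_i$ with $i\in I$. Let $B=\{X\in\mathfrak g^k:|\xi_j(X_l)|\le1\text{ for all }j,l\}$, and define
$$m_{p,q}(W)=\max_{X\in B}\Bigg(\sum_{\substack{|I|=|J|\\ a(I)=p,\ w(J)=q}}\Big[\det\big(\xi_j(u_i(X))\big)_{i\in I,\,j\in J}\Big]^2\Bigg)^{1/2}.$$
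In particular $m_{0,0}=1$. Formula (5) below shows that these numbers do not depend on the basis $(u_i)$.

Finally, for $T\ge1$ and $W\neq0$, set
$$\varepsilon_W(T)=\max_{p,q\ge1}\big(H(W)\,m_{p,q}(W)\,T^{p-\operatorname{wt}W}\big)^{1/q},$$
$$\Psi_k(T)=\min\Big(\{1\}\cup\big\{\varepsilon_W(T):0\ne W\in\mathcal W_k,\ H(W)\le T^{\operatorname{wt}W}\big\}\Big).$$
The last minimum is over a finite set.

### 1.3. New results

The first theorem replaces the dichotomy of [1, Theorem 1.1] by a two-sided estimate. It applies to non-Diophantine groups as well.

**Theorem A.** *For every $G$ and every $k\ge1$ there is $C>0$ with the following property. For almost every $\mathbf g\in G^k$ there is $K\geq1$ such that, for all large $n$,*
$$(\log n)^{-C}\,\Psi_k\big(n(\log n)^C\big)\le\delta_{\mathbf g}(n)\le K\,\Psi_k(n/K).$$
*In particular, $\beta(\mathbf g)$ is almost surely equal to*
$$\beta_k=\frac1{\tau_k}\limsup_{T\to\infty}\frac{-\log\Psi_k(T)}{\log T}\in[0,\infty].\tag{2}$$

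For $N\in\mathcal W_d$ and $k\ge d$, let $N(k)\in\mathcal W_k$ be the $GL_k$-module generated by $N$. We will see that $\operatorname{wt}N(k)=\Pi_N(k)$, where $\Pi_N$ belongs to a finite list of rational polynomials of degree at most $s$. Define linear forms on $N$ by $\rho_j(v)=\xi_j(v(\mathbf Y))$, and put
$$\mu_J(N)=\Big\|\bigwedge_{j\in J}\rho_j\Big\|,\qquad\mu_\emptyset(N)=1.$$

**Definition.** Let $0\le r\le d$ and $0\le q\le sd$ be integers. A triple $(\Pi,r,q)$ is a *Liouville type* if, for every $A>0$, there is $0\ne N\in\mathcal W_d$ with $\Pi_N=\Pi$ and
$$\mu_J(N)\le(2H(N))^{-A}\quad\text{whenever }|J|>r\text{ or }w(J)>q.\tag{3}$$

There are finitely many Liouville types, and they do not depend on $k$. The pencils of [2] correspond to exact vanishing in (3).

**Theorem B.** *The group $G$ is Diophantine if and only if every Liouville type has $q\ge1$. In that case there is $k_0$ such that, for all $k\ge k_0$,*
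$$\tau_k\beta_k=R(k):=\max_{(\Pi,r,q)\text{ Liouville type}}\frac{\Pi(k)-sr}{q}.$$
*For these $k$ there is $C'=C'(G,k)$ such that, almost surely, $\delta_{\mathbf g}(n)\ge n^{-R(k)}(\log n)^{-C'}$ for all large $n$.*

*Consequently there is $F\in\mathbb Q(x)$ with $\beta_k=F(k)$ for all large $k$, and $\lim_k\beta_k\in\mathbb Q\cap(0,1]$. In particular, the rationality conjecture holds.*

For example, for the three-dimensional Riemannian Heisenberg group and large $k$, the maximum is attained by the type $(k(k-1),1,1)$. This recovers the value $\beta_k=1-1/k-2/k^2$ from [1].

**Theorem C.** *The following hold for simply connected groups with Riemannian metrics.*

*(a) Every number in $\mathbb Q\cap(0,1]$ is $\lim_k\beta_k$ for some Diophantine nilpotent group.*

*Moreover, there is a family $G_{\theta_1,\theta_2}$ of class $6$ and fixed dimension, whose structure constants are affine functions of $(\theta_1,\theta_2)$ with rational coefficients, such that:*

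*(b) For every $k\ge6$ and every real $\beta\ge1$, some $G_{\theta_1,0}$ is Diophantine and has $\beta_k=\beta$.*

*(c) Every $G_{\sqrt2,\theta}$ is Diophantine. Its limit $\lim_k\beta_k$ is $1/2$ for almost every $\theta$, and $2/3$ for every Liouville number $\theta$.*

By (b), and in contrast with the rational case, $k_0$ cannot be bounded in terms of $d$. By (c), the limit is not determined by the algebraic relations among the structure constants, since these are the same for all transcendental $\theta$.

**Method.** The measure estimate comes from Kleinbock and Margulis [8]. Using maximal covolumes to study irrational manifolds is an idea of Kleinbock [7]. Submodularity is used in [2, 4], following Stuhler and Grayson, to obtain exactly invariant subspaces. Here we need a version with bounded error at each scale, Proposition 3. A related reduction to invariant subspaces appears in the work of Deng and Ni on systolic growth [5].

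The main point in Theorem B is a comparison of two quantities. Since there are finitely many triples $(\Pi,r,q)$, an approximate pencil that is not of Liouville type improves the approximation by a bounded power of its height. Passing from $N$ to $N(k)$, on the other hand, raises the height in positive degrees to a power that tends to infinity with $k$.

Throughout, implied constants may depend on $G$, $k$ and the fixed choices above. They never depend on the subspaces or on the scale parameters.

## 2. Preliminaries

### 2.1. Words and lattice vectors

For $v=\sum_i v_i\in V_k$ with $v_i\in V_k^{[i]}$, put $|v|=\max_i\|v_i\|^{1/a_i}$.

**Lemma 1.** *For almost every $X\in\mathfrak g^k$, the tuple $\mathbf g=\exp X$ satisfies $|B_{\mathbf g}(n)|\asymp n^{\tau_k}$. Moreover, there is $K_0=K_0(X)\ge1$ such that the following hold for $n\ge1$ and $0<\varepsilon\le1/K_0$.*

1. *If $\delta_{\mathbf g}(n)\le\varepsilon$, then some $0\ne v\in\Delta$ has $|v|\le K_0n$ and $|v(X)|'\le K_0\varepsilon$.*
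2. *If some $0\ne v\in\Delta$ has $|v|\le n$ and $|v(X)|'\le\varepsilon$, then $\delta_{\mathbf g}(K_0n)\le K_0\varepsilon$.*

*Proof.* Give $\bigoplus_{i\ge1}V_k^{[i]}$ the Campbell–Hausdorff product, and let $\Gamma$ be the subgroup generated by $x_1,\dots,x_k$. By [1, Lemma 3.5 and Proposition 3.9]:

- $\Gamma$ is a lattice in this group;
- $c\Gamma\subset\Delta^+$ and $c\Delta^+\subset\Gamma$ for some integer $c\ge1$;
- the word length of $\gamma\in\Gamma$ is $\asymp|\gamma|$.

By the Bass–Guivarc'h formula, $\Gamma$ has growth $\asymp n^{\tau_k}$.

For $0\ne v\in\Delta$, the polynomial map $X\mapsto v(X)$ is nonzero, because the rational laws have been factored out. So almost every $X$ satisfies $v(X)\ne0$ for all such $v$. Fix such an $X$. Then $\gamma\mapsto\exp\gamma(X)$ is an isomorphism from $\Gamma$ onto $\langle\mathbf g\rangle$. Indeed, if $\gamma(X)+z=0$ with $z\in Z$, then $c(z+\gamma)\in\Delta$ vanishes at $X$, so $\gamma=0$.

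For (1), take $\gamma\ne0$ of length at most $n$ with $\operatorname{dist}(1,\exp\gamma(X))\le\varepsilon$. If $\varepsilon$ is small, there is $z\in Z$ with $|z+\gamma(X)|'\ll\varepsilon$. Then $\|z\|\ll_Xn^s$, and $v=c(z+\gamma)$ has the required properties.

For (2), write $v=z+v^+$. If $\varepsilon$ is small, then $v^+\ne0$, since $Z$ is discrete. The element $\gamma=cv^+$ has length $\ll n$, and $\exp\gamma(X)=\exp(c\,v(X))$. ∎

Since $\exp$ is a covering map, a property of Lebesgue almost every $X$ gives a property of Haar almost every $\mathbf g$.

### 2.2. Polynomials and non-divergence

Let $P\ne0$ be a polynomial on $\mathbb R^m$ of degree at most $\ell$, where $\ell\ge1$, and let $\Omega$ be a convex body. The Remez-type inequality of Brudnyi and Ganzburg, in the form [1, Proposition 2.8], gives
$$\big|\{X\in\Omega:|P(X)|\le\eta\max_\Omega|P|\}\big|\le4m\,\eta^{1/\ell}|\Omega|.$$
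Integrating this tail bound gives
$$\frac1{|\Omega|}\int_\Omega\log|P|=\log\max_\Omega|P|+O_{m,\ell}(1).\tag{4}$$
Also, the maximum norms over two fixed convex bodies are equivalent on polynomials of bounded degree.

We use the following case of [8, Theorem 5.2].

**Non-divergence.** *Let $\|\cdot\|_X$, for $X\in\mathbb R^m$, be Euclidean norms on $\mathbb R^l$ whose Gram matrices are polynomial in $X$ of degree at most $2s$. Let $\Omega$ be a ball and let $\rho>0$. Suppose that for every nonzero rational subspace $W$, the supremum over $X\in\Omega$ of the covolume of $W\cap\mathbb Z^l$ is at least $\rho$. Then, for all $\eta>0$,*
$$\big|\{X\in\Omega:\|v\|_X<\eta\text{ for some }0\ne v\in\mathbb Z^l\}\big|\ll_{m,l,s,\rho}\eta^\kappa|\Omega|,$$
*where $\kappa=\kappa(m,l,s)>0$.*

To obtain this, apply the cited theorem to the square root of the Gram matrix. The squared covolumes are polynomials of bounded degree, so its goodness hypothesis follows from the Remez-type inequality.

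### 2.3. Covolumes

For $T\ge1$, $\varepsilon>0$ and $X\in\mathfrak g^k$, define a Euclidean norm on $V_k$ by
$$\|v\|_{T,\varepsilon,X}^2=\sum_{i=0}^sT^{-2a_i}\|v_i\|^2+\sum_{j=1}^d\varepsilon^{-2w_j}\xi_j(v(X))^2.$$
For a rational subspace $W$, let $\operatorname{cov}_{T,\varepsilon}(W,X)$ be the covolume of $W\cap\Delta$ in this norm. Its square is a polynomial in $X$ of degree at most $2s\dim V_k$.

Let $W\in\mathcal W_k$ have homogeneous orthonormal basis $(u_i)$. The vectors $T^{a(\{i\})}u_i$ have Gram matrix $1+M^{\mathsf t}M$, where $M_{ji}=\varepsilon^{-w_j}T^{a(\{i\})}\xi_j(u_i(X))$. By the Cauchy–Binet formula, $\det(1+M^{\mathsf t}M)$ is the sum of the squares of all minors of $M$, including the empty one. Hence
$$\operatorname{cov}_{T,\varepsilon}(W,X)^2=\frac{H(W)^2}{T^{2\operatorname{wt}W}}\sum_{|I|=|J|}T^{2a(I)}\varepsilon^{-2w(J)}\Big[\det\big(\xi_j(u_i(X))\big)_{i\in I,\,j\in J}\Big]^2.\tag{5}$$
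It follows that
$$\max_{X\in B}\operatorname{cov}_{T,\varepsilon}(W,X)\asymp D_{T,\varepsilon}(W):=H(W)\max_{p,q\ge0}m_{p,q}(W)\,T^{p-\operatorname{wt}W}\varepsilon^{-q}.\tag{6}$$
Note that $D_{T,\varepsilon}(0)=1$.

**Lemma 2.** *The function $\Psi_k$ is positive and non-increasing. Moreover:*

1. *$D_{T,\Psi_k(T)}(W)\ge1$ for all $W\in\mathcal W_k$.*
2. *For $0<\varepsilon<1$, we have $\Psi_k(T)\le\varepsilon$ if and only if $D_{T,\varepsilon}(W)\le1$ for some $0\ne W\in\mathcal W_k$.*
3. *Let $\alpha>0$ and $0<c\le1$. If $D_{T,T^{-\alpha}}(W)\ge c$ for all $T\ge1$ and all $W\in\mathcal W_k$, then $\Psi_k(T)\gg_{c,\alpha}T^{-\alpha}$.*

*Proof.* A nonzero vector of $\Delta$ does not vanish identically, so $\varepsilon_W(T)>0$. Monotonicity holds because $m_{p,q}(W)=0$ for $p>\operatorname{wt}W$.

The only nonzero term in (6) with $p=0$ or $q=0$ is $H(W)T^{-\operatorname{wt}W}$. With this observation, (1) and (2) follow directly from the definition of $\Psi_k$.

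For (3), we may assume $\varepsilon=\Psi_k(T)<1$. Take $W\ne0$ with $D_{T,\varepsilon}(W)\le1$. Every nonzero term in (6) has $\operatorname{wt}W-p+q\ge1$. Thus, with $L=2/c$,
$$D_{LT,L\varepsilon}(W)\le L^{-1}<c.$$
Since $D$ is non-increasing in $\varepsilon$, this forces $L\varepsilon>(LT)^{-\alpha}$. ∎

## 3. Proof of Theorem A

**Proposition 3.** *Uniformly in $T\ge1$ and $\varepsilon>0$,*
$$\inf_{W\text{ rational}}\ \max_{X\in B}\operatorname{cov}_{T,\varepsilon}(W,X)\ \gg\ \inf_{W\in\mathcal W_k}D_{T,\varepsilon}(W).$$

*Proof.* For rational $W$, put
$$f(W)=\frac1{|B|}\int_B\log\operatorname{cov}_{T,\varepsilon}(W,X)\,dX.$$
By (4),
$$f(W)=\log\max_{X\in B}\operatorname{cov}_{T,\varepsilon}(W,X)+O(1).\tag{7}$$
In any Euclidean lattice, $\operatorname{cov}(W+W')\operatorname{cov}(W\cap W')\le\operatorname{cov}(W)\operatorname{cov}(W')$ [6, Lemma 5.6]. Taking logarithms and integrating,
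$$f(W+W')+f(W\cap W')\le f(W)+f(W').\tag{8}$$

Since $GL_k(\mathbb Q)$ is dense in $GL_k(\mathbb R)$, there is a finite set $S\subset GL_k(\mathbb Q)$ whose image in $\operatorname{End}(V_k)$ has the same linear span as the image of $GL_k(\mathbb R)$. A rational subspace stable under $S$ therefore belongs to $\mathcal W_k$.

Let $g\in S$, and view $X$ as a linear map $\mathbb R^k\to\mathfrak g$. The map $g$ preserves the grading, and $(gv)(X)=v(Xg)$. Hence $\|gv\|_{T,\varepsilon,X}\ll\|v\|_{T,\varepsilon,Xg}$. A fixed integer multiple of the operator $g$ maps $\Delta$ into $\Delta$. Therefore
$$\operatorname{cov}_{T,\varepsilon}(gW,X)\ll\operatorname{cov}_{T,\varepsilon}(W,Xg).$$
The maximum norms on $B$ and $Bg$ are equivalent, so (7) gives
$$f(gW)\le f(W)+c_1\qquad(g\in S),\tag{9}$$
where $c_1\geq0$ is independent of $T$, $\varepsilon$ and $W$.

Let $f_0=\inf f$. It is finite, because all the covolumes are at least $T^{-s\dim V_k}$. Choose $W_0$ with $f(W_0)\le f_0+1$. As long as $W_j$ is not stable under $S$, choose $g\in S$ with $gW_j\not\subset W_j$ and put $W_{j+1}=W_j+gW_j$. By (8), (9) and the inequality $f(W_j\cap gW_j)\ge f_0$,
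$$f(W_{j+1})-f_0\le2\big(f(W_j)-f_0\big)+c_1.$$
The process stops after at most $\dim V_k$ steps. It produces $W\in\mathcal W_k$ with $f(W)\le f_0+2^{\dim V_k}(1+c_1)$. Now apply (6) and (7). ∎

**Lower bound in Theorem A.** For an integer $t\ge1$, put $T=e^t$ and $\varepsilon=\Psi_k(T)$. By Lemma 2(1) and Proposition 3, the norms $\|\cdot\|_{T,\varepsilon,X}$ satisfy the non-divergence hypothesis on every ball containing $B$, with $\rho$ independent of $t$.

Apply non-divergence with $\eta=t^{-b}$, where $b=2/\kappa$. By the Borel–Cantelli lemma, for almost every $X$ and all large $t$,
$$\|v\|_{T,\varepsilon,X}\ge t^{-b}\qquad\text{for all }0\ne v\in\Delta.$$
All weights are at least $1$. So a vector satisfying
$$|v|\le t^{-b-1}T,\qquad|v(X)|'\le t^{-b-1}\varepsilon\tag{10}$$
has $\|v\|_{T,\varepsilon,X}\ll t^{-b-1}$. Thus, for large $t$, no nonzero vector of $\Delta$ satisfies (10).

Put $C=b+2$. Given a large $n$, take $t=\lfloor\log(n(\log n)^C)\rfloor$. Then $t\sim\log n$ and $t^{-b-1}T\ge K_0n$. Lemma 1(1) and the monotonicity of $\Psi_k$ give
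$$\delta_{\mathbf g}(n)>K_0^{-1}t^{-b-1}\Psi_k(T)\ge(\log n)^{-C}\Psi_k\big(n(\log n)^C\big).$$

**Upper bound in Theorem A.** Fix $X$ as in Lemma 1. Let $T\ge1$ and $\varepsilon=\Psi_k(T)$.

If $\varepsilon<1$, Lemma 2(2) gives $W\ne0$ with $D_{T,\varepsilon}(W)\le1$. By (6) and the equivalence of norms on polynomials, $\operatorname{cov}_{T,\varepsilon}(W,X)\ll_X1$. Minkowski's theorem gives $0\ne v\in W\cap\Delta$ with $\|v\|_{T,\varepsilon,X}\ll_X1$. Hence $|v|\le K_1T$ and $|v(X)|'\le K_1\varepsilon$ for some $K_1=K_1(X)>1$.

If $\varepsilon\le1/(K_0K_1)$, Lemma 1(2) yields $\delta_{\mathbf g}(K_0K_1T)\le K_0K_1\varepsilon$. Otherwise $\delta_{\mathbf g}(K_0K_1T)\le\delta_{\mathbf g}(1)\ll_X\varepsilon$. Since $\Psi_k$ is non-increasing, the upper bound follows for a suitable $K$.

Formula (2) follows from the two bounds and $|B_{\mathbf g}(n)|\asymp n^{\tau_k}$. ∎

## 4. Proof of Theorem B

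### 4.1. Dependence on $k$

For $1\le i\le s$, let $\mathcal M_i$ be the space of Lie polynomials that are multilinear in $x_1,\dots,x_i$, modulo the span of the rational laws among them. It is a module for the symmetric group $\mathfrak S_i$, defined over $\mathbb Q$.

Linear substitutions make $\mathbb R^k\mapsto V_k^{[i]}$ a homogeneous polynomial functor of degree $i$, defined over $\mathbb Q$, with linearisation $\mathcal M_i$. By Schur–Weyl duality [9, Chapter I, Appendix A], it is naturally isomorphic to $\mathcal M_i\otimes_{\mathfrak S_i}(\mathbb R^k)^{\otimes i}$. Decomposing the $\mathcal M_i$ into irreducibles gives natural isomorphisms, defined over $\mathbb Q$,
$$V_k\cong\bigoplus_{|\lambda|\le s}P_\lambda\otimes E^\lambda(\mathbb R^k).$$
Here $E^\lambda$ is the Schur functor of the partition $\lambda$. The multiplicity spaces $P_\lambda$ do not depend on $k$, and we identify them rationally with coordinate spaces. The empty partition accounts for $P_\emptyset=V_k^{[0]}$, with its lattice $Z$. The dimension $\nu_\lambda(k)$ of $E^\lambda(\mathbb R^k)$ is a rational polynomial in $k$ of degree $|\lambda|$.

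Let $k\ge d$; note that $d\ge s$. The modules $E^\lambda(\mathbb R^k)$ with $|\lambda|\le s$ are then nonzero, absolutely irreducible and pairwise non-isomorphic. So the elements of $\mathcal W_k$ are exactly the spaces
$$N(k)=\bigoplus_\lambda N_\lambda\otimes E^\lambda(\mathbb R^k),\qquad N_\lambda\subset P_\lambda\text{ rational}.$$
Thus $N=N(d)\mapsto N(k)$ is a bijection $\mathcal W_d\to\mathcal W_k$, and
$$\Pi_N(k)=\sum_\lambda a_{|\lambda|}\,\nu_\lambda(k)\dim N_\lambda.$$
Only finitely many such polynomials occur. Since $\mathfrak g$ has class exactly $s$, we have $V_d^{[s]}\ne0$. So $\tau_k$ is a rational polynomial of degree $s$.

In rational bases of the Schur modules, $N(k)$ is a direct sum containing $\nu_\lambda(k)$ copies of each $N_\lambda$. A fixed rational change of coordinates changes heights by bounded factors. Therefore
$$\log H(N(k))=\sum_\lambda\nu_\lambda(k)\log H(N_\lambda)+O(1).\tag{11}$$
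Write $h(N)=\log(2H(N))$. Comparing (11) for $k$ and for $d$ gives
$$\log H(N(k))\le C_k\,h(N).\tag{12}$$
The grading is orthogonal and compatible with $\Delta$, so $H(N)=\prod_iH(N^{[i]})$. Also, restricting linear forms to a subspace does not increase the norm of their exterior product. Hence
$$h(N^{[s]})\le h(N)-\log H(N^{[0]}),\qquad\mu_J(N^{[s]})\le\mu_J(N).\tag{13}$$

**Lemma 4.** *Let $k\ge d$, $N\in\mathcal W_d$, $t\ge0$ and $\alpha>0$. Put*
$$\Lambda=\log D_{e^t,e^{-\alpha t}}(N(k)),\qquad\Lambda_0=\log H(N(k))-t\,\Pi_N(k).$$
*Then*
$$\Lambda\le\Lambda_0+\max_J\big\{t(s|J|+\alpha w(J))+\log\mu_J(N)\big\}+O(1),\tag{14}$$
*and, for every $J$,*
$$\Lambda\ge\Lambda_0+t\alpha w(J)+\log\mu_J(N)-O(1),\tag{15}$$
$$\Lambda\ge\Lambda_0+t(s|J|+\alpha w(J))+\log\mu_J(N^{[s]})-O(1).\tag{16}$$

*Proof.* Let $\mu_J(N(k),X)$ be the norm of the exterior product of the forms $v\mapsto\xi_j(v(X))$ on $N(k)$, for $j\in J$. We claim that
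$$\max_{X\in B}\mu_J(N(k),X)\asymp\mu_J(N).$$
Identify $\mathfrak g$ with $\mathbb R^d$ using $\mathbf Y$. Each $X\in B$ induces a map $X_*:V_k\to V_d$ of bounded norm. It sends $N(k)$ into $N$, and $v(X)=(X_*v)(\mathbf Y)$. This gives $\ll$.

Conversely, the inclusion $\iota:V_d\to V_k$ sends $N$ into $N(k)$. For $X_0=(Y_1,\dots,Y_d,0,\dots,0)\in B$ we have $v(\mathbf Y)=(\iota v)(X_0)$. This gives $\gg$.

By Cauchy–Binet, $\mu_J(N(k),X)^2$ is the sum over $I$ of the squared determinants in (5). Each such $I$ has $0\le a(I)\le s|J|$. With (6), this proves (14) and (15). For (16), keep only those $I$ for which all $u_i$, $i\in I$, have degree $s$, and apply the claim to $N^{[s]}$. ∎

**Lemma 5.** *If $J_0,J\subset\{1,\dots,d\}$ and $|J|>|J_0|$, then*
$$\max_{j\notin J_0}\mu_{J_0\cup\{j\}}(N)\gg\mu_{J_0}(N)\,\mu_J(N).$$

*Proof.* Assume $\mu_{J_0}(N)\ne0$. Let $U\subset N^*$ be the span of the $\rho_j$ with $j\in J_0$, and let $\eta=\max_j\operatorname{dist}(\rho_j,U)$. The left side equals $\eta\,\mu_{J_0}(N)$.

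For $j\in J$, split $\rho_j$ into its projection to $U$ and a remainder of norm at most $\eta$. The exterior product of the projections vanishes, because $|J|>\dim U$. The $\rho_j$ have bounded norms, so $\mu_J(N)\ll\eta$. ∎

### 4.2. The lower bound for $\beta_k$

Let $(\Pi,r,q)$ be a Liouville type and let $k\ge d$. Suppose $\alpha>0$ satisfies
$$\eta:=\Pi(k)-sr-\alpha q>0.$$
For large $A$, choose $N$ as in (3) and put $t=\sqrt A\,h(N)$. Then $t\ge\sqrt A\log2$, and (12) gives $\log H(N(k))\le C_kt/\sqrt A$.

We estimate the terms of (14), with $\Lambda_0$ included. A term with $|J|\le r$ and $w(J)\le q$ is at most
$$t\big(C_k/\sqrt A-\eta\big).$$
By (3), every other term is at most
$$t\big(C_k/\sqrt A+sd+\alpha sd-\sqrt A\big).$$
So $\Lambda\to-\infty$ as $A\to\infty$. By Lemma 2(2), $\Psi_k(T)\le T^{-\alpha}$ for arbitrarily large $T$. Hence $\tau_k\beta_k\ge\alpha$.

If some Liouville type has $q=0$, then $(\Pi,0,0)$ is also a Liouville type, because (3) then concerns every nonempty $J$. Since $\Pi(k)>0$, every $\alpha$ is allowed. So $\beta_k=\infty$ for $k\ge d$, and $G$ is not Diophantine.

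From now on, assume that every Liouville type has $q\ge1$. We have proved that
$$\tau_k\beta_k\ge R(k)\qquad(k\ge d).\tag{17}$$

### 4.3. The upper bound for $\beta_k$

There are only finitely many triples $(\Pi_N,r,q)$. Hence there is $A_0\ge1$, **independent of $k$**, with the following property:

> $(*)$ If $N\ne0$ satisfies (3) for $r$, $q$ and $A=A_0$, then $(\Pi_N,r,q)$ is a Liouville type.

Indeed, for each triple that is not a Liouville type, no $N$ with that polynomial satisfies (3) once $A$ is large enough.

Let $\sigma(k)=\operatorname{wt}\big(\bigoplus_{i<s}V_k^{[i]}\big)$, a polynomial of degree at most $s-1$. The triple $(\Pi_{V_d^{[s]}},d,sd)$ is a Liouville type, since (3) is vacuous for it. So $R(k)$ grows at least like a positive multiple of $k^s$. We can therefore choose $k_0\ge d$ such that, for all $k\ge k_0$,
$$\nu_\lambda(k)\ge2A_0\,\nu_\lambda(d)\qquad(1\le|\lambda|\le s),\tag{18}$$
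$$R(k)\ge\sigma(k)+(2A_0+1)sd.\tag{19}$$

**Proposition 6.** *Let $k\ge k_0$ and $\alpha=R(k)$. Then $D_{T,T^{-\alpha}}(W)\gg1$ for all $T\ge1$ and all $W\in\mathcal W_k$.*

*Proof.* Write $T=e^t$, $W=N(k)$ and $D=D_{T,T^{-\alpha}}$.

*Step 1: the height in degree zero.* Write $W=W^{[0]}\oplus W'$, where $W'$ is the part of positive degree. Since $m_{p,q}(W)\ge m_{p,q}(W')$ and $\dim W^{[0]}\le d$,
$$D(W)\ge H(W^{[0]})\,T^{-sd}\,D(W').$$
If $H(W^{[0]})>T^{sd}$, we may therefore replace $W$ by $W'$. Since $D(0)=1$, we may assume that $N\ne0$ and $\log H(N^{[0]})\le sdt$.

By (11) and (18),
$$\log H(W)\ge2A_0\big(h(N)-\log H(N^{[0]})\big)-O(1).$$
Together with (13), this gives the two estimates
$$\log H(W)\ge A_0h(N^{[s]})-O(1),\tag{20}$$
$$\log H(W)\ge2A_0h(N)-2A_0sdt-O(1).\tag{21}$$

*Step 2: choosing a minor.* Among the sets $J$ with
$$\mu_J(N^{[s]})>e^{-A_0h(N^{[s]})},$$
choose $J_0$ of maximal weight $w(J_0)$. The empty set always qualifies. Put $r=|J_0|$ and $q=w(J_0)$.

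If $N^{[s]}\ne0$, then $(\Pi_{N^{[s]}},d,q)$ is a Liouville type, by maximality and $(*)$. The definition of $R(k)$ gives
$$\alpha q\ge\Pi_{N^{[s]}}(k)-sd.\tag{22}$$
This inequality also holds trivially if $N^{[s]}=0$.

*Step 3: the case where $(\Pi_N,r,q)$ is a Liouville type.* Here $\alpha q\ge\Pi_N(k)-sr$. Apply (16) with $J=J_0$, and use (20):
$$\log D(W)\ge t\big(\alpha q+sr-\Pi_N(k)\big)-O(1)\ge-O(1).$$

*Step 4: the remaining case.* By $(*)$, there is $J$ with $\mu_J(N)>e^{-A_0h(N)}$ and either $w(J)>q$ or $|J|>r$. We claim that some $J_1$ satisfies
$$w(J_1)\ge q+1,\qquad\mu_{J_1}(N)\gg e^{-2A_0h(N)}.$$
If $w(J)>q$, take $J_1=J$. Otherwise $|J|>|J_0|$. By (13), $\mu_{J_0}(N)>e^{-A_0h(N)}$, so Lemma 5 supplies a set $J_1=J_0\cup\{j\}$ as required.

Apply (15) to $J_1$, and use (21):
$$\log D(W)\ge t\big(\alpha(q+1)-\Pi_N(k)-2A_0sd\big)-O(1).$$
We have $\Pi_N(k)\le\Pi_{N^{[s]}}(k)+\sigma(k)$. By (22), the coefficient of $t$ is therefore at least $\alpha-\sigma(k)-(2A_0+1)sd$. This is non-negative by (19). ∎

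### 4.4. Conclusion

Let $k\ge k_0$. Proposition 6 and Lemma 2(3) give $\Psi_k(T)\gg T^{-R(k)}$. Theorem A now gives the stated lower bound for $\delta_{\mathbf g}(n)$, and $\tau_k\beta_k\le R(k)$. By (17), equality holds.

Passing to a subtuple cannot decrease $\delta_{\mathbf g}(n)$. So $\beta_k$ is also finite for $k<k_0$, and $G$ is Diophantine.

The function $R$ is the maximum of finitely many rational polynomials, so it agrees with one of them for large $k$. Since $\tau_k$ is a rational polynomial, $\beta_k$ is eventually given by an element of $\mathbb Q(x)$. Writing $[k^s]$ for the coefficient of $k^s$, we obtain
$$\lim_{k\to\infty}\beta_k=\max_{(\Pi,r,q)\text{ Liouville type}}\frac{[k^s]\,\Pi}{q\,[k^s]\,\tau_k}.\tag{23}$$
This number is rational. It is positive because $R(k)$ has order $k^s$. It is at most $1$ because $[k^s]\Pi\le[k^s]\tau_k$. ∎

In (23) it suffices to use types whose witnesses $N$ in (3) lie in $V_d^{[s]}$. Indeed, when $\deg\Pi=s$, replacing a witness $N$ by $N^{[s]}\neq0$ preserves (3), by (13), and preserves the leading coefficient. Among the witnesses for $A=1,2,\dots$, infinitely many give the same polynomial $\Pi_{N^{[s]}}$.

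## 5. Proof of Theorem C

### 5.1. A construction

We extend the construction of [1, §4]. Let $s\ge2$, and suppose that $E^\lambda$ has multiplicity at least $b$ in degree $s$ of the free Lie algebra. There is then a rational splitting, natural in $\mathbb R^k$,
$$\mathcal F_k^{[s]}=\big(\mathbb R^b\otimes E^\lambda(\mathbb R^k)\big)\oplus Q_k.$$
Put $E=E^\lambda(\mathbb R^s)$ and fix a rational basis of $E$. Given a surjective linear map $\Theta:\mathbb R^b\otimes E\to\mathbb R^m$ with $m\ge1$, define
$$\mathfrak g=\mathcal F_s/(\ker\Theta\oplus Q_s).$$
This Lie algebra has class $s$, and the last term of its lower central series is $\mathbb R^m$. Let $G$ be the associated simply connected group, with a Riemannian metric.

Let $k\ge s$. There are no nonzero laws of degree less than $s$. Such a law would polarise to a nonzero multilinear law, which cannot vanish on the generators of $\mathfrak g$.

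In degree $s$, the space $Q_k$ evaluates to zero, and
$$(v\otimes f)(X)=\Theta\big(v\otimes E^\lambda(\bar X)f\big),$$
where $\bar X:\mathbb R^k\to\mathfrak g/[\mathfrak g,\mathfrak g]=\mathbb R^s$ is induced by $X$. The laws form a $GL_k$-submodule. They are therefore exactly
$$Q_k\oplus\big(L\otimes E^\lambda(\mathbb R^k)\big),\qquad L=\{v\in\mathbb R^b:\Theta(v\otimes E)=0\}.\tag{24}$$
Assume that $L\cap\mathbb Q^b=0$. Then $V_k^{[s]}=\mathbb R^b\otimes E^\lambda(\mathbb R^k)$, and $\tau_k$ does not depend on $\Theta$.

For a rational subspace $U\subset\mathbb R^b$, let $\Theta_U$ be the restriction of $\Theta$ to $U\otimes E$, and let $N=U\otimes E^\lambda(\mathbb R^d)$. The map $E^\lambda(\bar{\mathbf Y})$ is a fixed surjection, so
$$\max_{|J|=j}\mu_J(N)\asymp\|\wedge^j\Theta_U\|.$$
Also $h(N)\asymp\log(2H(U))$. If $G$ is Diophantine, (23) therefore becomes
$$\lim_k\beta_k=\max\frac{u}{bq}.\tag{25}$$
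The maximum is over pairs $u,q\ge1$ such that, for every $A$, some rational $U$ of dimension $u$ satisfies $\|\wedge^{q+1}\Theta_U\|\le(2H(U))^{-A}$.

### 5.2. Part (a)

Let $1\le a\le b$ be integers. By Witt's formula, the partition $\lambda=(s-2,2)$ has multiplicity $\lfloor(s-1)/2\rfloor-1$ for $s\ge4$; see the weight computation in [1, Appendix A.2]. Choose $s$ so large that this multiplicity is at least $b$ and $\dim E\ge a$.

Let $\varphi_1,\dots,\varphi_a$ be distinct coordinate forms on $E$, and put
$$\Theta(v\otimes f)=\Big(\sum_{i\le a}v_i\varphi_i(f),\ v_{a+1}\varphi_1(f),\ \dots,\ v_b\varphi_1(f)\Big).$$
This map is onto $\mathbb R^{1+b-a}$, and $L=0$. The laws (24) are rational, so $G$ is Diophantine by [1, Theorem 1.1].

The matrix of $\Theta$ is integral. Contract the exterior product of $q+1$ of its rows with the primitive integer multivector representing $U\otimes E$. The result is an integer multivector, so it is zero or has norm at least $1$. Hence $\|\wedge^{q+1}\Theta_U\|$ is either zero or $\gg H(U)^{-\dim E}$. Thus (25) is the maximum of $\dim U/(b\operatorname{rank}\Theta_U)$ over rational $U\ne0$.

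The projection of the image of $\Theta_U$ to the last $b-a$ coordinates has dimension $\dim U-\dim(U\cap\mathbb R^a)$. If $U\cap\mathbb R^a\ne0$, the image also contains the first coordinate axis. It follows that $\dim U\le a\operatorname{rank}\Theta_U$, with equality for $U=\mathbb R^a$. The limit is $a/b$. ∎

### 5.3. The family $G_{\theta_1,\theta_2}$

Take $s=6$, $b=3$ and $\lambda=(3,2,1)$. This partition has multiplicity $3$, by a computation of Thrall reproduced in [1, Appendix A.2]. Let $\varphi$ be a coordinate form on $E$, and put
$$\Theta=\pi\otimes\varphi,\qquad\pi(v)=(v_2-\theta_1v_1,\ v_3-\theta_2v_1).$$
This defines $G_{\theta_1,\theta_2}$. Here $L=\mathbb R(1,\theta_1,\theta_2)$. We always take $\theta_1$ irrational, so that $L\cap\mathbb Q^3=0$.

Let $\omega$ be the supremum of the numbers $\omega'$ for which $|v_2-\theta_1v_1|\le|v_1|^{-\omega'}$ has infinitely many integer solutions with $v_1\ne0$. If $\omega<\omega'<\infty$, then
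$$\|\pi v\|\gg_{\omega'}\|v\|^{-\omega'}\qquad(0\ne v\in\mathbb Z^3).\tag{26}$$
To see this, use the first coordinate when $v_1\ne0$, and note that $\|\pi v\|\ge1$ when $v_1=0$. By (24), (26) and [1, Theorem 1.1], the group $G_{\theta_1,\theta_2}$ is Diophantine whenever $\omega<\infty$.

**Part (b).** Fix $k\ge6$ and $\beta\ge1$, and write $\nu=\nu_\lambda(k)$. By the theory of continued fractions, $\omega$ takes every value in $[1,\infty)$. Choose $\theta_1$ with $\omega=\beta\tau_k/6$, and take $\theta_2=0$. Since $\tau_k\geq6\nu$, we have $\omega\ge\nu$. We compute (2) directly.

First let $W=\mathbb Rv\otimes E^\lambda(\mathbb R^k)$, with $v\in\mathbb Z^3$ primitive. Then $H(W)\asymp\|v\|^\nu$ and $\operatorname{wt}W=6\nu$. Evaluation on $W$ has rank at most one, so the only nonzero $m_{p,q}$ with $q\ge1$ is $m_{6,1}(W)\asymp\|\pi v\|/\|v\|$. Hence
$$\varepsilon_W(T)\asymp\big(\|v\|/T^6\big)^{\nu-1}\|\pi v\|.\tag{27}$$
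Take $v=(v_1,v_2,0)$ running through good approximations to $\theta_1$, and take $T=H(W)^{1/(6\nu)}\asymp\|v\|^{1/6}$. Then (27) gives $\tau_k\beta_k\ge6\omega$.

Conversely, let $\omega'>\omega$. If $H(W)\le T^{6\nu}$, then $\|v\|\ll T^6$. By (26) and (27),
$$\varepsilon_W(T)\gg\big(\|v\|/T^6\big)^{\nu-1-\omega'}T^{-6\omega'}\gg T^{-6\omega'}.$$

Every other nonzero $W\in\mathcal W_k$ either has a nonzero component of degree at most $5$, or contains $v\otimes E^\lambda(\mathbb R^k)$ for a unit vector $v$ orthogonal to $L$. In both cases it contains a homogeneous unit vector at distance $\gg1$ from the image of the laws. So $m_{p,1}(W)\gg1$ for some $p$, and
$$\varepsilon_W(T)\gg T^{-\tau_k}\ge T^{-6\omega}.$$
Therefore $\tau_k\beta_k=6\omega$, that is, $\beta_k=\beta$. ∎

**Part (c).** Take $(\theta_1,\theta_2)=(\sqrt2,\theta)$. Then $\omega=1$, so the group is Diophantine. We evaluate (25).

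Lines contribute at most $1/3$. For $U=\mathbb R^3$ the rank is $2$, and the contribution is $1/2$. Planes contribute at most $1/3$ with $q\ge2$, and $2/3$ if $q=1$ is allowed.

Let $U=y^\perp$ with $y\in\mathbb Z^3$ primitive. Then $H(U)=\|y\|$. The cross product of the two rows of $\pi$ is $(1,\sqrt2,\theta)$, so
$$\|\wedge^2\Theta_U\|\asymp\frac{|y_1+y_2\sqrt2+y_3\theta|}{\|y\|}.$$
If $\theta$ is a Liouville number, vectors with $y_2=0$ show that $(u,q)=(2,1)$ is allowed. The limit is then $2/3$.

For almost every $\theta$, we have $|y_1+y_2\sqrt2+y_3\theta|\gg\|y\|^{-4}$ for all $0\ne y\in\mathbb Z^3$. This follows from the Borel–Cantelli lemma when $y_3\ne0$, and from Liouville's inequality when $y_3=0$. For these $\theta$ the pair $(2,1)$ is not allowed, and the limit is $1/2$. ∎

When $\theta$ is Liouville, it is transcendental, so $\wedge^2\Theta_U$ does not vanish for any rational plane $U$. Theorem B would therefore be false if (3) were replaced by exact vanishing.
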